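\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\poly}{poly}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Subspace Designs]{Subspace Designs based on Monotone Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A strong subspace design is a family of subspaces $H_i$ of $\F_q^m$, each of codimension at most $\eps m$, such that $\sum_i\dim(W\cap H_i)$ is small for every subspace $W$ of dimension at most $s$. The best bound one can hope for is about $\dim(W)/\eps$.

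Guruswami and Kopparty attained this bound explicitly when $q>m$. Over smaller fields, the function field construction of Guruswami, Xing and Yuan loses a factor of $\log_q m$, and it gives no nontrivial bound when $q$ is fixed and $s=\Omega(m)$.

We construct designs over every finite field whose bound is arbitrarily close to $\dim(W)/\eps$. For $s\le \eps m/(4\lceil\log_q m\rceil)$ we get the bound $2\dim(W)/\eps$ with $q^{\Omega(\eps m/s)}$ subspaces, as over large fields. For fixed $\eps$ and larger $s$, up to linear in $m$, we get $(m/s)^{\Omega(1)}$ subspaces. The latter are interleaved Reed--Solomon codes whose coordinates are moved by increasing maps, and these maps come from an elementary zig-zag construction. As a consequence we obtain explicit lossless dimension expanders of constant degree over every finite field.
\end{abstract}

\maketitle

\section{Introduction}

Expanders, condensers and extractors all have linear-algebraic counterparts, in which dimension is measured instead of cardinality. Forbes and Guruswami~\cite{FG15} showed that several of these counterparts can be built from a single object, the \emph{subspace design}. The large-field constructions of subspace designs are nearly optimal. This paper is about what can be done over a fixed field such as $\F_2$.

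\begin{defn}
A collection $(H_i)$ of subspaces of a vector space $V$ is an $(s,L)$-strong subspace design if $\sum_i\dim(W\cap H_i)\le L$ for every $s$-dimensional subspace $W\subseteq V$. We call it a \emph{$C$-design up to dimension $s$} if it is an $(s',Cs')$-strong subspace design for every $s'\le s$.
\end{defn}

We want $M$ subspaces of $\F_q^m$, each of codimension at most $\eps m$, with $M$ and $s$ large and $C$ small. Any $M$ subspaces form an $M$-design. On the other hand, any $\lceil 1/\eps\rceil-1$ subspaces of this codimension share a nonzero vector, so $C\ge 1/\eps-1$ as soon as $M\ge 1/\eps$.

Guruswami and Xing~\cite{GX13} introduced subspace designs for use in list decoding. The first explicit construction\footnote{Explicit means that bases of the subspaces are computed deterministically in time $\poly(q,m,M)$.} with $C=O(1/\eps)$ is the following.

\begin{theorem}[Guruswami and Kopparty~\cite{GK16}]\label{thm:GKintro}
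Let $\eps\in(0,1)$, $s\le\eps m/4$ and $q>m$. There are $q^{\Omega(\eps m/s)}$ explicit subspaces of $\F_q^m$, each of codimension at most $\eps m$, that form a $(2/\eps)$-design up to dimension $s$.
\end{theorem}

Guruswami, Xing and Yuan~\cite{GXY18} used cyclotomic function fields to drop the hypothesis $q>m$. Their main theorem states that, for every $q$ and every $s\le \eps m/4$, one can construct a design with
\begin{equation}\label{eq:GXY}
M=\Omega\bigl(q^{\lfloor \eps m/(2s)\rfloor}/\eps\bigr),\qquad C=\frac{2\lceil\log_q m\rceil}{\eps}.
\end{equation}
For fixed $q$, this improves on the trivial bound $C=M$ only when $s=O(\eps m/\log\log m)$. They left open the problem of matching Theorem~\ref{thm:GKintro} over small fields. They also singled out the case of constantly many subspaces with $s=\Omega(m)$, since it would give a simpler route to constant-degree dimension expanders.

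Recent work has concentrated on small codimension $t$. For $t=s$, Guo, Raj, Shangguan and Zhang~\cite{GRSZ26} obtain $L=O(sm)$ over non-prime fields of size at least $\poly(s)$, and Cohen, Doron and Goldgraber~\cite{CDG26} obtain $L=O(q^3sm)$ over every finite field. These bounds are tight up to constants for $t=s$ and fixed $q$, but at codimension $\eps m$ they are far above $s/\eps$. Goyal, Guruswami and Hsieh~\cite{GGH26} reach $L=O(sm/t)$ over every finite field, with $t=\poly(s)\,q^{s^2}$; this forces $s=O(\sqrt{\log m})$. Liu~\cite{Liu26} reduces their codimension at the price of a weaker intersection bound. To our knowledge, for fixed $q$ and $\eps$, no explicit design with $C$ independent of $m$ and $M$ was known for larger $s$.

\medskip\noindent{\bf Our construction.}
We remove the factor $\log_q m$ from the bound in \eqref{eq:GXY}, bring the leading constant arbitrarily close to $1$, and allow $s$ to be linear in $m$.

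\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $c$ with the following property. Let $q$ be a prime power, let $\eps,\zeta\in(0,1)$, and let $m,s\ge1$ and $M\ge2$ be integers. Assume that
\[
\text{\rm (a)}\quad s\le\frac{\zeta\eps m}{\lceil\log_q(mM)\rceil}
\qquad\text{or}\qquad
\text{\rm (b)}\quad s\le\Bigl(\frac{\zeta\eps}{M}\Bigr)^{c}m .
\]
Then there are $M$ explicit subspaces of $\F_q^m$, each of dimension at least $(1-\eps)m$, that form an $\bigl(s',\frac{s'}{(1-\zeta)\eps}\bigr)$-strong subspace design for all $s'\le s$.
\end{theorem}

Take $\zeta=1/2$, so that $C=2/\eps$. If $s\le\eps m/(4\lceil\log_q m\rceil)$, then (a) holds with $M=q^{\lfloor\eps m/(4s)\rfloor}$. In this range, therefore, Theorem~\ref{thm:GKintro} is true over every finite field. For larger $s$, case (b) gives $M=\lfloor\frac\eps2(m/s)^{1/c}\rfloor$ subspaces. In particular, for all constants $M$ and $\eps$ there is a $(2/\eps)$-design of $M$ subspaces of $\F_2^m$ up to dimension $\Omega(m)$. This settles the case singled out in \cite{GXY18}.

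The theorem has two limitations. First, when $s$ is much larger than $\eps m/\log_q m$, the number of subspaces is polynomial in $m/s$, and not exponential as in Theorem~\ref{thm:GKintro} and \eqref{eq:GXY}. We leave the exponential count in that range open. (Remark~\ref{rmk:range} explains why the proof of \eqref{eq:GXY} does not seem to reach that range either.) Second, we do not treat codimension $t=O(s)$ with $s$ much smaller than $m$, which is the setting of \cite{GRSZ26,CDG26}.

\medskip\noindent{\bf Application to dimension expanders over small fields.}
A dimension expander of degree $d$ is a family of $d$ linear maps on $\F^n$ whose images enlarge every subspace of small dimension. It is called lossless if the dimension grows by a factor $(1-o(1))d$.

\begin{theorem}\label{thm:dimexp}
For every prime power $q$ and all integers $d>16$ and $n\ge1$, there are explicit linear maps $A_1,\dots,A_d:\F_q^n\to\F_q^n$ such that
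\[
\dim\bigl(A_1V+\dots+A_dV\bigr)\ge\bigl(d-4\sqrt d\bigr)\dim V
\]
for every subspace $V$ of dimension at most $n/d^{2c+1}$.
\end{theorem}

The deduction is a variant of the tensor-then-condense method of \cite{FG15}. Put $\theta=d^{-1/2}$. Apply case (b) with $m=n$ and $M=d$, once with $(\eps,\zeta)=(\theta,1/2)$ and once with $(\eps,\zeta)=(1-\theta,\theta)$. This gives a $(2/\theta)$-design $(H_i)$ and a $(1-\theta)^{-2}$-design $(H_i')$, both up to dimension $n/d^{2c}$. Since $\operatorname{codim}H_i\le\theta n\le\dim H_i'$, we can choose $A_i$ with kernel $H_i$ and image inside $H_i'$. The space $W=\sum_iA_iV$ has dimension at most $n/d^{2c}$, and $A_iV\subseteq W\cap H_i'$. Hence
\[
\frac{\dim W}{(1-\theta)^2}\ge\sum_i\dim A_iV=d\dim V-\sum_i\dim(V\cap H_i)\ge(1-2\theta)d\dim V .
\]
The theorem follows from $(1-\theta)^2(1-2\theta)\ge1-4\theta$.

Guruswami, Resch and Xing~\cite{GRX21} constructed lossless dimension expanders over fields of size $\Omega(n)$. Theirs expand subspaces of dimension up to $\Omega(n/d)$, which is better than our threshold. Over a fixed finite field, the designs of \cite{GXY18} lead to logarithmic degree. Constant degree was known through the monotone expanders of Bourgain and Yehudayoff~\cite{BY13}, which rest on a spectral gap theorem for $\mathrm{SL}_2(\mathbb R)$ and are not known to be lossless. We do not use their theorem.

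\medskip\noindent{\bf Construction approach.}
Both cases rely on a simple induction. To bound $\sum_i\dim(W\cap H_i)$, it is enough to prove the bound in one nonzero quotient of $W$ and then pass to the kernel. It follows that a direct sum of $C$-designs is a $C$-design. Now take a design over $\F_{q^r}$ and view it over $\F_q$, as was done for weak designs in \cite{GK16}. After extending scalars back to $\F_{q^r}$, it splits as the direct sum of its $r$ Galois conjugates. So it is still a $C$-design, and case (a) follows.

Case (b) needs a different construction. We split the ambient space into $k$ blocks. The subspace $H_i$ is an interleaved Reed--Solomon code of length $k$, in which the coordinates of block $j$ are moved by an increasing map $\phi_{ij}$. Following Dvir and Shpilka~\cite{DS11}, we replace subspaces by their sets of leading positions, on which increasing maps act. Counting the zeros of a determinant, in the spirit of \cite{GK16}, shows that $W\cap H_i$ has a set of positions that remain leading in about an $\eps$ fraction of the blocks. If the maps $\phi_{ij}$ send these sets to nearly disjoint places, then $W$ has a large projection on some block. That projection is the quotient we need.

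The maps must be defined on all of $[n]$ and must enlarge the range only slightly. For this reason a monotone expander, whose maps are partial, is not enough. We write positions in a mixed radix and shift the digits at random. An iterated zig-zag product~\cite{RVW02} reduces the randomness to a constant number of bits, with each shifted digit supplying the seed for the next. Dvir and Wigderson~\cite{DW10} observed that products of this kind preserve monotonicity, and they obtained near-constant degree by iterating. The new point is how we handle overflow. We shift only every second digit and let it carry into its neighbor, so that the map stays increasing. A second pass then shifts the other digits.

\medskip\noindent{\bf Organization.}
Section~\ref{sec:2} contains the induction and its consequence for subfields. In Section~\ref{sec:3} we build subspace designs from increasing maps and construct the maps. In Section~\ref{sec:4} we choose the parameters and prove Theorem~\ref{thm:main}.

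\section{Preliminaries on subspace designs}\label{sec:2}

\noindent{\bf Notation.}
We write $[n]=\{0,1,\dots,n-1\}$. Increasing always means strictly increasing. Products of ordered sets are ordered lexicographically, with the first coordinate the most significant. For an injection $\tau$, let $P_\tau$ be the isometry of $\ell^2$ spaces that sends the indicator of a point $x$ to the indicator of $\tau(x)$. For operators, $\|\cdot\|$ is the operator norm.

If $(H_i)$ is a $C$-design up to dimension $s$ in $V$, and $V'\subseteq V$ is a subspace, then $(H_i\cap V')$ is such a design in $V'$, and no codimension increases. We may therefore always work in an ambient space of dimension larger than $m$.

\medskip\noindent{\bf Quotients and subfields.}

\begin{lemma}\label{lem:peel}
Let $(H_i)$ be a finite collection of subspaces of $V$. Suppose that for every subspace $W$ with $0<\dim W\le s$ there is a linear map $\pi$ on $V$ such that $\pi(W)\ne0$ and
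\[
\sum_i\dim\pi(W\cap H_i)\le C\dim\pi(W).
\]
Then $(H_i)$ is a $C$-design up to dimension $s$.
\end{lemma}

\begin{proof}
We use induction on $\dim W$, the case $W=0$ being trivial. Put $W'=W\cap\ker\pi$, a proper subspace of $W$. Since $\dim(W\cap H_i)=\dim\pi(W\cap H_i)+\dim(W'\cap H_i)$, we get
\[
\sum_i\dim(W\cap H_i)\le C\dim\pi(W)+C\dim W'=C\dim W.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:descent}
Let $Q=q^r$, and let $(H_i)$ be a $C$-design up to dimension $s$ in $\F_Q^n$, over $\F_Q$. Then the same sets, regarded as $\F_q$-subspaces of $\F_Q^n\cong\F_q^{rn}$, form a $C$-design up to dimension $s$ over $\F_q$.
\end{lemma}

\begin{proof}
For $v\in\F_Q^n$ and $j\in[r]$, let $v^{(j)}$ be obtained by raising every coordinate to the power $q^j$. The map $v\mapsto v^{(j)}$ is a semilinear bijection, so $(H_i^{(j)})_i$ is a $C$-design up to dimension $s$ for each $j$.

Put $K_i=\bigoplus_{j}H_i^{(j)}\subseteq(\F_Q^n)^r$. Let $Y\subseteq(\F_Q^n)^r$ be an $\F_Q$-subspace with $0<\dim Y\le s$, and let $\pi_j$ be a projection to a summand with $\pi_j(Y)\neq0$. Then $\pi_j(Y\cap K_i)\subseteq\pi_j(Y)\cap H_i^{(j)}$, so the hypothesis of Lemma~\ref{lem:peel} holds. Thus $(K_i)$ is a $C$-design up to dimension $s$.

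Consider the $\F_q$-linear map $\iota(v)=(v^{(0)},\dots,v^{(r-1)})$. The Moore matrix of a basis of $\F_Q/\F_q$ is invertible, so $\iota$ takes an $\F_q$-basis of $\F_Q^n$ to an $\F_Q$-basis of $(\F_Q^n)^r$. Hence, for every $\F_q$-subspace $W$, the $\F_Q$-span $\widetilde W$ of $\iota(W)$ has dimension $\dim_{\F_q}W$. Moreover $\widetilde{W\cap H_i}\subseteq\widetilde W\cap K_i$. If $\dim_{\F_q}W\le s$, it follows that
\[
\sum_i\dim_{\F_q}(W\cap H_i)\le\sum_i\dim_{\F_Q}(\widetilde W\cap K_i)\le C\dim_{\F_q}W.\qedhere
\]
\end{proof}

It is pointed out in \cite{GXY18} that this change of field need not preserve a strong $(s,L)$ design. There is no conflict, because Lemma~\ref{lem:descent} assumes the linear bound in all dimensions up to $s$.

\medskip\noindent{\bf Folded Reed--Solomon designs.}
For case (a) we use the following precise form of Theorem~\ref{thm:GKintro}.

\begin{theorem}[\cite{GK16}]\label{thm:GK}
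Let $1\le t\le n<Q$ and $Mt<Q$, and let $\gamma$ generate $\F_Q^*$. For $i\in[M]$, let $H_i$ consist of the polynomials in $\F_Q[X]$ of degree less than $n$ that vanish at $\gamma^{it+u}$ for all $u\in[t]$. Then $H_i$ has codimension $t$, and every subspace $W$ of dimension $s'\le t$ satisfies
\[
\sum_i\dim(W\cap H_i)\le\frac{(n-1)s'}{t-s'+1}.
\]
\end{theorem}

\section{Construction of subspace design}\label{sec:3}

\subsection{Leading positions}
Let $\F$ be any field, and index the coordinates of $\F^n$ by $[n]$. The leading position of a nonzero vector is the least index at which it is nonzero. For a subspace $Y\subseteq\F^n$, let $\lead(Y)$ be the set of leading positions of its nonzero vectors. Gaussian elimination shows that $|\lead(Y)|=\dim Y$.

An increasing map $\phi:[n]\to[n']$ defines a linear injection $B_\phi:\F^n\to\F^{n'}$, which moves coordinate $x$ to position $\phi(x)$ and puts zeros elsewhere. It satisfies $\lead(B_\phi Y)=\phi(\lead(Y))$.

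Let $\F[z]^n_{\le e}$ be the space of vectors of $n$ polynomials of degree at most $e$. For an $\F$-subspace $U$ of it and $\alpha\in\F$, write $U(\alpha)=\{f(\alpha):f\in U\}\subseteq\F^n$.

\begin{lemma}\label{lem:pivot}
Let $U\subseteq\F[z]^n_{\le e}$ be an $\F$-subspace, and let $\alpha_0,\dots,\alpha_{k-1}\in\F$ be distinct. There is a set $X\subseteq[n]$ such that $\dim U(\alpha_j)\le|X|\le\dim U$ for all $j$, and
\[
\sum_{j\in[k]}\bigl|X\cap\lead(U(\alpha_j))\bigr|\ge(k-e)|X| .
\]
\end{lemma}

\begin{proof}
We may assume $U\ne0$. Let $\rho\le\dim U$ be the dimension of the span of $U$ over $\F(z)$. Every $(\rho+1)\times(\rho+1)$ minor of a matrix with rows in $U$ vanishes identically, so $\dim U(\alpha_j)\le\rho$.

Choose a $\rho\times n$ matrix $G$ of rank $\rho$ over $\F(z)$ whose rows lie in $U$. By the Euclidean algorithm there is $T\in\mathrm{GL}_\rho(\F[z])$ such that $TG$ is in row echelon form. Let $X$ be the set of its $\rho$ pivot columns, and let $g_x\ne0$ be the pivot entry in column $x$. The product $\prod_{x\in X}g_x$ equals the constant $\det T$ times the minor of $G$ on the columns $X$. Hence $\sum_{x\in X}\deg g_x\le e\rho$.

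Every row of $T(\alpha_j)G(\alpha_j)$ lies in $U(\alpha_j)$. If $g_x(\alpha_j)\ne0$, then the row containing $g_x$ evaluates to a vector with leading position $x$. So the number of pairs $(x,j)\in X\times[k]$ with $x\notin\lead(U(\alpha_j))$ is at most $\sum_x\deg g_x\le e\rho$.
\end{proof}

\subsection{Construction}

\begin{defn}
A family of increasing maps $\phi_{ij}:[n]\to[n']$, with $i\in[M]$ and $j\in[k]$, is \emph{$(s,\beta)$-mixing} if
\[
\frac1k\sum_{j\in[k]}\bigl|\phi_{ij}(X)\cap\phi_{i'j}(X')\bigr|\le\beta\sqrt{|X|\,|X'|}
\]
for all $i\ne i'$ and all sets $X,X'\subseteq[n]$ of size at most $s$.
\end{defn}

Fix such a family, distinct elements $\alpha_0,\dots,\alpha_{k-1}$ of $\F$, and an integer $t$ with $1\le t\le k$. For $i\in[M]$ define
\begin{equation}\label{eq:design}
H_i=\Bigl\{\bigl(B_{\phi_{ij}}f(\alpha_j)\bigr)_{j\in[k]}:\ f\in\F[z]^n_{\le k-t}\Bigr\}\subseteq(\F^{n'})^k .
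\end{equation}
A polynomial of degree less than $k$ is determined by its values at the $\alpha_j$. So this parametrization is injective, and $\dim H_i=(k-t+1)n$.

\begin{theorem}\label{thm:design}
If $t/k>\beta M/2$, then the subspaces \eqref{eq:design} form a $C$-design up to dimension $s$, where $C=(t/k-\beta M/2)^{-1}$.
\end{theorem}

\begin{proof}
Let $0<\dim W\le s$. Write $\pi_j$ for the projection to block $j$, and put $w=\max_j\dim\pi_j(W)>0$. Let $U_i\subseteq\F[z]^n_{\le k-t}$ be the space that parametrizes $W\cap H_i$, so that
\[
\pi_j(W\cap H_i)=B_{\phi_{ij}}U_i(\alpha_j).
\]
Let $X_i$ be the set that Lemma~\ref{lem:pivot} gives for $U_i$, and put $X_{ij}=X_i\cap\lead(U_i(\alpha_j))$. Then $|X_i|\le s$ and $\sum_j|X_{ij}|\ge t|X_i|$.

For each $j$, all the sets $\phi_{ij}(X_{ij})$ lie in $\lead(\pi_j(W))$, which has at most $w$ elements. By inclusion--exclusion,
\[
w\ge\sum_i|X_{ij}|-\sum_{i<i'}\bigl|\phi_{ij}(X_i)\cap\phi_{i'j}(X_{i'})\bigr| .
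\]
Average over $j$, and use the mixing property together with $\sqrt{ab}\le(a+b)/2$. This gives
\[
w\ge\frac tk\sum_i|X_i|-\beta\sum_{i<i'}\frac{|X_i|+|X_{i'}|}{2}\ge\Bigl(\frac tk-\frac{\beta M}{2}\Bigr)\sum_i|X_i| .
\]
Now choose $j$ with $\dim\pi_j(W)=w$. Since $\dim\pi_j(W\cap H_i)=\dim U_i(\alpha_j)\le|X_i|$, we obtain $\sum_i\dim\pi_j(W\cap H_i)\le C\dim\pi_j(W)$. Lemma~\ref{lem:peel} finishes the proof.
\end{proof}

\subsection{Picking the monotone maps}\label{subsec:maps}
We need a mixing family with $n'$ close to $n$, with $s=\Omega(n)$, and with $k$ independent of $n$. Let $S$ be the shift by $1$ on $\ell^2(\ZZ)$, and put $J_p=\frac1p\sum_{a\in[p]}S^a$.

The first lemma is a standard derandomization by pessimistic estimators~\cite{Rag88}. Small sets with small Fourier coefficients are also the starting point of \cite{DS11,DW10}.

\begin{lemma}\label{lem:bias}
There is an absolute constant $h_*\ge2^{10}$ with the following property. Given integers $h\ge h_*$ and $1\le p\le h^{12}$, one can find in time $\poly(h)$ elements $a_0,\dots,a_{h-1}\in[p]$ such that
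\[
\Bigl\|\frac1h\sum_{u\in[h]}S^{a_u}-J_p\Bigr\|\le h^{-1/3}.
\]
\end{lemma}

\begin{proof}
Put $\xi_\theta(a)=e^{2\pi ia\theta}-\frac1p\sum_{b\in[p]}e^{2\pi ib\theta}$. By the Fourier transform, the norm in question equals $\sup_\theta|\frac1h\sum_u\xi_\theta(a_u)|$. Each $\xi_\theta(a)$ is $4\pi p$-Lipschitz in $\theta$. So restricting $\theta$ to the multiples of $1/(ph)$ in $[0,1)$ changes the supremum by at most $2\pi/h$.

Let $\Xi$ be the list of the $4ph$ functions $\pm\operatorname{Re}\xi_\theta$ and $\pm\operatorname{Im}\xi_\theta$ for these $\theta$, and put $\mu=h^{-1/2}$. Each $\xi\in\Xi$ has mean zero on $[p]$ and takes values in an interval of length $2$. By Hoeffding's lemma, the mean of $e^{\mu\xi(a)}$ over $a\in[p]$ is at most $e^{\mu^2/2}$. We can therefore choose $a_0,a_1,\dots$ in turn so that each choice multiplies the potential
\[
\sum_{\xi\in\Xi}\exp\Bigl(\mu\sum_u\xi(a_u)\Bigr)
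\]
by at most $e^{\mu^2}$. The slack in the exponent lets us make the choice with $O(\log h)$ bits of relative precision. The final potential is at most $4eph$. Hence $\frac1h\sum_u\xi(a_u)\le h^{-1/2}\ln(4eph)$ for all $\xi\in\Xi$. The norm is thus $O(h^{-1/2}\log h)$, which is at most $h^{-1/3}$ for large $h$.
\end{proof}

Next we imitate independent random translations of many coordinates by a small family of increasing maps. The size of the family does not depend on the number of coordinates.

\begin{lemma}\label{lem:zigzag}
Let $h_1,\dots,h_g$ and $p_1,\dots,p_g$ be integers with $h_1\ge h_*$, $h_{v+1}=4h_v$ and $h_v^3\le p_v\le h_v^{12}$. There are increasing bijections $\tau_y:\ZZ^g\to\ZZ^g$, for $y\in[h_1^2]$, such that at every point $\tau_y$ adds a number between $0$ and $2p_v-2$ to coordinate $v$, and
\[
\Bigl\|\frac1{h_1^2}\sum_yP_{\tau_y}-J_{p_1}^2\otimes\dots\otimes J_{p_g}^2\Bigr\|\le3\sum_{v=1}^gh_v^{-1/3}.
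\]
After $\poly(h_g)$ preprocessing, the maps can be evaluated in polynomial time.
\end{lemma}

\begin{proof}
We use induction on $g$. Write $p=p_1$ and $J=J_p$. Take $a_0,\dots,a_{h_1-1}\in[p]$ from Lemma~\ref{lem:bias}, and put $A=\frac1{h_1}\sum_uS^{a_u}$. Identify $y\in[h_1^2]$ with a pair $(u,u')\in[h_1]^2$. For $g=1$, let $\tau_y(z)=z+a_u+a_{u'}$. The average is $A^2$, and $\|A^2-J^2\|\le2h_1^{-1/3}$.

For $g>1$, let $\tau'_0,\dots,\tau'_{E-1}$ be the family already built for coordinates $2,\dots,g$, where $E=h_2^2=16h_1^2$. Let $G'$ be the average of the operators $P_{\tau'_y}$. For $z\in\ZZ$ and $w\in\ZZ^{g-1}$ define
\[
\tau_{(u,u')}(z,w)=\bigl(z+a_u+a_{u'},\ \tau'_{(z+a_u)\bmod E}(w)\bigr).
\]
This bijection translates the first coordinate by a constant, and it is increasing in $w$ for each fixed $z$. So it is increasing. The average of the operators $P_{\tau_y}$ is
\[
G=(A\otimes I)\,P_\chi\,(A\otimes I),\qquad\text{where }\chi(z,w)=(z,\tau'_{z\bmod E}(w)).
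\]
All of these operators have norm at most $1$. Replacing both copies of $A$ by $J$ therefore changes $G$ by at most $2h_1^{-1/3}$ in norm.

Now consider $\Delta=(J\otimes I)(P_\chi-I\otimes G')(J\otimes I)$ as a block matrix indexed by the first coordinate. Its $(z'',z)$ block is
\[
\frac1{p^2}\sum_{z'}\bigl(P_{\tau'_{z'\bmod E}}-G'\bigr),
\]
where $z'$ runs over the interval of integers with $z'-z\in[p]$ and $z''-z'\in[p]$. Any $E$ consecutive terms sum to zero, so the block has norm at most $2E/p^2$. It vanishes unless $0\le z''-z\le2p-2$. Adding up these block diagonals gives
\[
\|\Delta\|\le\frac{4E}{p}\le\frac{64}{h_1}\le h_1^{-1/3}.
\]
Hence $\|G-J^2\otimes G'\|\le3h_1^{-1/3}$, and the induction hypothesis for $G'$ completes the proof.
\end{proof}

\begin{theorem}\label{thm:maps}
Let $h\ge h_*$ be a power of two, let $n\ge h^8$, and put $D=64h^4$. In time $\poly(n)$ one can construct increasing maps $\psi_y:[n]\to[n']$, for $y\in[D]$, with $n'\le(1+4/h)n$, such that
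\begin{equation}\label{eq:spread}
\Bigl\|\frac1D\sum_{y\in[D]}\mathbf 1_{\psi_y(X)}\Bigr\|_2\le13h^{-1/3}\sqrt{|X|}
\end{equation}
for every $X\subseteq[n]$ with $|X|\le n/h^2$.
\end{theorem}

\begin{proof}
\emph{The digits.} Put $h_v=2^vh$. Let $\ell$ be the largest even integer with $h\,h_1^3\cdots h_\ell^3\le n$. We have $\ell\ge2$, since $h\,h_1^3h_2^3=512h^7\le n$. Set
\[
p_0=h,\qquad p_v=h_v^3\quad(1\le v<\ell),\qquad p_\ell=\Bigl\lceil\frac{n}{p_0\cdots p_{\ell-1}}\Bigr\rceil .
\]
By the choice of $\ell$, we have $h_\ell^3\le p_\ell\le h_\ell^3h_{\ell+1}^3h_{\ell+2}^3\le h_\ell^{12}$. Also $n\le p_0\cdots p_\ell\le(1+h_\ell^{-3})n$. Put $n'=\prod_{v=0}^\ell(p_v+2)$. Then
\[
\ln(n'/n)\le h_\ell^{-3}+\frac2h+2\sum_{v\ge1}h_v^{-3}\le\frac3h,
\]
so $n'\le(1+4/h)n$.

Let $\Omega_0=[p_0]\times\dots\times[p_\ell]$. Let $\Omega_1$ be obtained from $\Omega_0$ by replacing $p_v$ with $p_v+2$ for even $v$, and $\Omega_2$ by doing so for all $v$. Preserving order, we identify $[n]$ with an initial segment of $\Omega_0$, and $[n']$ with $\Omega_2$.

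\smallskip
\emph{The two passes.} The first pass takes a point $x\in\Omega_0$. For each odd $v$, it merges digits $v-1$ and $v$ into the integer $z_v=p_vx_{v-1}+x_v$. It adds to $z_v$ a number $\sigma_v$ with $0\le\sigma_v\le2p_v-2$. It then splits the result into its quotient and remainder modulo $p_v$. Digit $\ell$ is left alone. Each carry is at most $2$, so the output lies in $\Omega_1$.

The second pass takes a point $x\in\Omega_1$ and does the same for each even $v\ge2$, with $z_v=(p_v+2)x_{v-1}+x_v$ and with division by $p_v+2$. Digit $0$ is left alone. Again $0\le\sigma_v\le2p_v-2$, so each carry is at most $2$ and the output lies in $\Omega_2$. Merging and splitting preserve the lexicographic order.

In the \emph{actual} first pass, we move the vector $(z_1,z_3,\dots,z_{\ell-1})$ by one of the $h_1^2$ maps that Lemma~\ref{lem:zigzag} gives for the pairs $(h_v,p_v)$ with $v$ odd. In the actual second pass, we move $(z_2,z_4,\dots,z_\ell)$ by one of the $h_2^2$ maps that it gives for even $v\ge2$. Both passes are increasing. The maps $\psi_y$ are the $h_1^2h_2^2=D$ compositions, restricted to $[n]$. They can be computed in time $\poly(n)$, as $h_\ell\le n$.

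In the \emph{ideal} passes, we take $\sigma_v=a_v+b_v$, where all the $a_v,b_v\in[p_v]$ are independent and uniform.

For $\nu=1,2$, let $\Phi_\nu,T_\nu:\ell^2(\Omega_{\nu-1})\to\ell^2(\Omega_\nu)$ be the averaging operators of the actual and the ideal pass $\nu$. They are averages of isometries, so they have norm at most $1$. In merged coordinates, $\Phi_\nu-T_\nu$ is a restriction of the operator bounded in Lemma~\ref{lem:zigzag}, tensored with the identity on the untouched digit. With $\Phi=\Phi_2\Phi_1$ and $T=T_2T_1$, we get
\begin{equation}\label{eq:close}
\|\Phi-T\|\le3\sum_{v\ge1}h_v^{-1/3}\le12h^{-1/3}.
\end{equation}

\smallskip
\emph{The ideal passes spread every point.} Fix the input $x\in\Omega_0$ and all the $b_v$, and let $x''\in\Omega_2$ be the output of the two ideal passes. For $1\le v\le\ell$, let $\kappa_v$ be the carry from digit $v$ into digit $v-1$, and put $\kappa_{\ell+1}=0$. By construction,
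\begin{align*}
x''_v&=\bigl((x_v+a_v+b_v)\bmod p_v\bigr)+\kappa_{v+1}, &\kappa_v&=\Bigl\lfloor\frac{x_v+a_v+b_v}{p_v}\Bigr\rfloor &&(v\text{ odd}),\\
x''_v&=(x_v+\kappa_{v+1}+a_v+b_v)\bmod(p_v+2), &\kappa_v&=\Bigl\lfloor\frac{x_v+\kappa_{v+1}+a_v+b_v}{p_v+2}\Bigr\rfloor &&(v\text{ even}).
\end{align*}
In either case, $x''_v$ and $\kappa_{v+1}$ determine $a_v\in[p_v]$, and then $\kappa_v$. Going down from $v=\ell$, we see that $(x''_1,\dots,x''_\ell)$ determines $(a_1,\dots,a_\ell)$. So every value of $(x''_1,\dots,x''_\ell)$ has probability at most
\begin{equation}\label{eq:entries}
\frac1{p_1\cdots p_\ell}\le\frac hn .
\end{equation}
In particular, all entries of $T$ lie between $0$ and $h/n$. Its columns sum to $1$. For $|X|\le n/h^2$ this gives
\[
\|T\mathbf 1_X\|_2^2\le\|T\mathbf 1_X\|_\infty\|T\mathbf 1_X\|_1\le\frac{h|X|^2}{n}\le\frac{|X|}{h}.
\]
The left side of \eqref{eq:spread} is $\|\Phi\mathbf 1_X\|_2$. By \eqref{eq:close}, it is at most $(12h^{-1/3}+h^{-1/2})\sqrt{|X|}$.
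\end{proof}

\begin{cor}\label{cor:mixing}
In the setting of Theorem~\ref{thm:maps}, let $M\le D$ and $k=D^2$. In time $\poly(n)$ one can construct an $(n/h^2,\,169h^{-2/3})$-mixing family $\phi_{ij}:[n]\to[n']$, with $i\in[M]$ and $j\in[k]$.
\end{cor}

\begin{proof}
Since $D$ is a power of two, we can identify $[D]$ with $\F_D$ and $[k]$ with $\F_D^2$. For $j=(u,u')$ put $\phi_{ij}=\psi_{u+iu'}$. If $i\ne i'$ and $j$ is uniform, then $u+iu'$ and $u+i'u'$ are independent and uniform. So the average of $|\phi_{ij}(X)\cap\phi_{i'j}(X')|$ over $j$ is the inner product of $\frac1D\sum_y\mathbf 1_{\psi_y(X)}$ and $\frac1D\sum_y\mathbf 1_{\psi_y(X')}$. Now apply the Cauchy--Schwarz inequality and \eqref{eq:spread}.
\end{proof}

\begin{rmk}
The proof of Theorem~\ref{thm:maps} also gives an elementary construction of constant-degree monotone expanders, which were first constructed in \cite{BY13}. Fix a large $h$. Compose each $\psi_y$ with the $h+2$ cyclic rotations of digit $0$ of $\Omega_2$. Each rotation is a union of two increasing partial maps. If $R$ is the average of the rotations, then \eqref{eq:entries} shows that the entries of $RT$ are at most $1/n$. So, for $|X|\le n/2$,
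\[
\|R\Phi\mathbf 1_X\|_2\le\bigl(12h^{-1/3}+2^{-1/2}\bigr)\sqrt{|X|}\le\tfrac34\sqrt{|X|}.
\]
By Cauchy--Schwarz, the union of the images of $X$ has at least $\frac{16}9|X|$ points. This union is invariant under the rotations, so at least a $1-5/h$ fraction of it lies in $[n]\subseteq[n']$.
\end{rmk}

\section{Subspace design over small fields}\label{sec:4}

We now prove Theorem~\ref{thm:main}. In both cases we build a design over an extension $\F_{q^r}$, apply Lemma~\ref{lem:descent}, and restrict to an $m$-dimensional $\F_q$-subspace. The extension has size $\poly(q,m,M)$, so it can be found, with a generator, by exhaustive search.

\medskip\noindent{\bf The small dimension case.}
Assume (a), and put
\[
r=\lceil\log_q(mM)\rceil,\qquad Q=q^r,\qquad n=\lceil m/r\rceil,\qquad t=\lfloor\eps m/r\rfloor .
\]
Then $1\le s\le t\le n\le m<Q$, and $Mt<Mm\le Q$. So Theorem~\ref{thm:GK} applies. For $s'\le s$ we have $t-s'+1>\eps m/r-s\ge(1-\zeta)\eps m/r$. Since $n-1<m/r$,
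\[
\frac{n-1}{t-s'+1}\le\frac1{(1-\zeta)\eps}.
\]
The subspaces therefore form a $\frac1{(1-\zeta)\eps}$-design up to dimension $s$ over $\F_Q$. By Lemma~\ref{lem:descent}, the same holds over $\F_q$. There the ambient dimension is $rn\ge m$, and the codimension is $rt\le\eps m$. This proves case (a).

\begin{rmk}\label{rmk:range}
The bound \eqref{eq:GXY} is stated in \cite{GXY18} for all $s\le\eps m/4$, but its proof appears to require $s=O(\eps m/\log_q m)$. Up to a constant factor, this is the range of case (a). That proof evaluates functions at places of degree $r\approx\eps m/(2s)\ge2$. The function field is the cyclotomic one attached to a primitive polynomial $p$ of degree $d$, where $m=q^d-1$. The infinite places have degree $1$, and the place above $p$ has degree $d$. A place above any other monic irreducible $g$ has degree $f\deg g$, where $f$ is the order of $g$ modulo $p$. As $p$ divides $g^f-1$, this degree is at least $d$. So there are no places of degree $r$ when $1<r<d$. None of our proofs uses a result of \cite{GXY18}.
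\end{rmk}

\medskip\noindent{\bf The large dimension case.}
Assume (b). Let $h$ be the least power of two with
\[
h\ge h_*\qquad\text{and}\qquad h\ge\Bigl(\frac{1000M}{\zeta\eps}\Bigr)^{3/2}.
\]
Because $M/(\zeta\eps)\ge2$, we can fix the absolute constant $c$ so that $h^{18}\le(M/(\zeta\eps))^c$ always holds. Then (b) gives $m\ge h^{18}s$. Put
\[
D=64h^4,\quad k=D^2,\quad r=\lceil\log_qk\rceil,\quad n=\Bigl\lceil\frac m{rk}\Bigr\rceil,\quad t=\bigl\lceil(1-\zeta/2)\eps k\bigr\rceil .
\]
Note that $1\le t\le k$ and $M\le D$. Since $h\ge2^{10}$, we have $rk\le2^{12}h^8(12+8\log_2h)\le h^{10}$. It follows that $n\ge h^8s$ and $rkn\le m+rk\le(1+1/h)m$.

In particular $n\ge h^8$ and $s\le n/h^2$. Corollary~\ref{cor:mixing} then gives an $(s,\beta)$-mixing family with $\beta=169h^{-2/3}$ and $n\le n'\le(1+4/h)n$. By the choice of $h$, we have $\beta M/2\le\zeta\eps/2$. Hence
\[
\frac tk-\frac{\beta M}2\ge(1-\zeta)\eps .
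\]
The field $\F_{q^r}$ has at least $k$ elements. By Theorem~\ref{thm:design}, the subspaces \eqref{eq:design} over this field form a $\frac1{(1-\zeta)\eps}$-design up to dimension $s$. By Lemma~\ref{lem:descent}, they also do so over $\F_q$.

Over $\F_q$, the ambient dimension is $rkn'\ge m$. The codimension of each subspace is
\begin{align*}
r\bigl(k(n'-n)+(t-1)n\bigr)&\le rkn\Bigl(\frac4h+\Bigl(1-\frac\zeta2\Bigr)\eps\Bigr)\\
&\le\Bigl(\Bigl(1-\frac\zeta2\Bigr)\eps+\frac6h\Bigr)m\le\eps m .
\end{align*}
All steps take time $\poly(q,m)$. This proves case (b), and with it Theorem~\ref{thm:main}. \qed

\end{document}
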